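\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{example}{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ve}{\varepsilon}
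\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Non-free rational points on smooth hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the determinant method to show that the rational points of small freeness, in the sense of Peyre, are negligible on every smooth hypersurface of degree $d$ over $\QQ$ in at least $(1+o(1))d^2$ variables. We deduce the expected asymptotic formula for free points whenever there are at least $2^{d+1}-3$ variables.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a non-singular form $f\in\ZZ[x_1,\dots,x_n]$ of degree $d\geq 3$, with $n>d$, and let $V\subset\PP^{n-1}$ be the hypersurface $f=0$. A point $x\in V(\QQ)$ with coprime integer coordinates $x_1,\dots,x_n$ has height $H(x)=\max_i|x_i|$. We write $N_V(B)$ for the number of such points with $H(x)\leq B$. For $n>2^d(d-1)$, Birch \cite{birch} showed that
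\begin{equation}\label{eq:manin}
N_V(B)=cB^{n-d}+O_V(B^{n-d-\delta})
\end{equation}
for some $\delta>0$. This agrees with Manin's conjecture \cite{FMT}, and $c$ is the constant predicted by Peyre \cite{peyre-duke}. Recent work of Diao and Wurzinger \cite{DW} extends \eqref{eq:manin} to the range $n\geq 2^{d+1}-3$. (They count with a smooth weight, which we remove in Lemma~\ref{lem:DW}.)

In \cite{peyre-free}, Peyre attaches a freeness $\ell(x)\in[0,1]$ to each rational point and proposes that Manin's conjecture should be restricted to points whose freeness is not too small. For $\ve\geq 0$ put
$$
N_V^{\ve\text{-free}}(B)=\#\{x\in V(\QQ): H(x)\leq B,~\ell(x)\geq\ve\},
$$
and let $E_{V,\ve}(B)=N_V(B)-N_V^{\ve\text{-free}}(B)$ count the discarded points. Browning and Sawin \cite{BS} proved that $N_V^{\ve\text{-free}}(B)$ satisfies the asymptotic formula \eqref{eq:manin} provided that
\begin{equation}\label{eq:BS}
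n>3(d-1)2^{d-1}\quad\text{and}\quad
\ve<\frac{2n-3(d-1)2^d}{n(d^2-2d+3)-3(d-1)2^d}.
\end{equation}
Peyre's proposal has also been confirmed for Grassmannians by Browning, Horesh and Wilsch \cite{BHW}, although Sawin \cite{sawin} has shown that freeness does not detect every accumulating thin set.

Our aim is to show that $E_{V,\ve}(B)$ can be controlled as soon as $n$ is quadratic in $d$. For $\theta\geq 0$ define
$$
\Delta(\theta)=\min\left\{d,~3+(5+2\log d)\log(1+\theta)\right\},
$$
and set $n_d=(d-1)\left(d-1+\Delta(2d-1)\right)+1$. Then
\begin{equation}\label{eq:nd}
n_d\leq 2d^2-3d+2<2^{d+1}-3\quad\text{and}\quad n_d=d^2+O\left(d(\log d)^2\right).
\end{equation}

\begin{theorem}\label{t:asymp}
Let $d\geq 3$ and $n\geq 2^{d+1}-3$. For any $0\leq\ve\leq 1-n_d/n$ there exists $\delta>0$ such that
$$
N_V^{\ve\text{-free}}(B)=cB^{n-d}+O_{V,\ve}(B^{n-d-\delta}).
$$
\end{theorem}

For $d=3,4,5$ this requires $13$, $29$ and $61$ variables, where \eqref{eq:BS} requires $25$, $73$ and $193$. The bound for $\ve$ in \eqref{eq:BS} is less than $2/(d^2-2d+3)\leq 1/3$. For the same values of $n$ our bound exceeds $1/2$, and it tends to $1$ as $n\to\infty$.

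The exponential condition on $n$ in Theorem~\ref{t:asymp} is needed only to know \eqref{eq:manin}. Our main result does not involve it.

\begin{theorem}\label{t:main}
Let $d\geq 3$ and $n>n_d$. For any $0\leq\ve\leq 1-n_d/n$ there exists $\delta>0$ such that
$$
E_{V,\ve}(B)\ll_{V,\ve}B^{n-d-\delta}.
$$
\end{theorem}

Thus, for $n>n_d$, the Manin--Peyre formula for free points on $V$ is equivalent to the formula for all points. For example, if $f$ is diagonal and $n>d(d+1)$, then \eqref{eq:manin} is a standard consequence of Vinogradov's mean value theorem \cite{BDG,wooley}. The free points on diagonal hypersurfaces can therefore be counted in $(1+o(1))d^2$ variables.

We shall deduce Theorem~\ref{t:main} from an estimate that holds for every $n>d$.

\begin{theorem}\label{t:bound}
Let $n>d\geq 3$ and $0<\ve<1$, and put
\begin{equation}\label{eq:tau}
\tau=1-\frac{n-d}{n-2}\,\ve,\qquad \theta=\frac{(n-1)\tau}{d-1}.
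\end{equation}
Then, for any $\eta>0$, we have
$$
E_{V,\ve}(B)\ll_{V,\ve,\eta}B^{n-1-\theta+\Delta(\theta)+\eta}.
$$
\end{theorem}

An example in \S\ref{s:free} indicates how far these results could be improved. For each even $n\geq 6$ it provides a smooth hypersurface with $E_{V,\ve}(B)\gg B^{n-1-\theta-d}$. Hence the exponent in Theorem~\ref{t:bound} is within $2d$ of the best possible one, however large $n$ is.

We do not reach the range $1-n_d/n<\ve<1$, nor values of $n$ that are linear in $d$. The same example shows what this would entail. Theorem~\ref{t:main} applies when $(1-\ve)n\geq(1+o(1))d^2$. If its conclusion held for all $V$, for some $n$ and $\ve>0$ with $(1-\ve)n\leq\lambda d^2$ and $\lambda<1$, then every smooth hypersurface $W\subset\PP^{n-3}$ of degree $d$ would satisfy
\begin{equation}\label{eq:barrier}
N_W(P)\ll_W P^{n-(1-\lambda)d+6}.
\end{equation}
For fixed $\lambda$ and large $d$, we know of no such bound for arbitrary $W$ unless $n$ is exponentially large in $d$.

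As in \cite{BS}, our starting point is that a point of small freeness makes $\beta\nabla f(\x)$ nearly integral, for some real $\beta$ that is not too close to a fraction of small denominator. Browning and Sawin analyse this condition by Weyl differencing, which is the source of the exponential dependence on $d$. We instead restrict $\x$ to a residue class modulo $m$. This replaces $\beta$ by $\beta m^{d-1}$ in the terms of top degree, and in \S\ref{s:lattices} we choose $m$ so that the latter number has good Diophantine properties. In \S\ref{s:det} a determinant argument shows that each class then contains very few solutions. Summing over $\beta$ leads to about $2d^2$ variables. To reach $d^2$ we treat the digits of $\beta$ in base $m$ as further variables in the determinant.

The determinant method is due to Bombieri and Pila \cite{BP}, and was developed by Heath-Brown \cite{HB}. Its formulation through monomial orders goes back to Broberg \cite{broberg}. In one variable, the simplest case of Lemma~\ref{lem:det} is close to Coppersmith's theorem \cite{copp} on small roots of congruences; see \cite{BH} for the use of such ideas on integer points near curves. Dilating the variables in order to alter a frequency is also central to \cite{DW}, in a different form. Over $\FF_q(t)$, Hase-Liu \cite{HL} has obtained a saving of the same shape $n/(d-1)$ for the analogous gradient condition. He does so by bounding the dimension of a variety, and deduces Birch's theorem over function fields in quadratically many variables.

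Throughout the paper we put $D=d-1\geq 2$. We write $\|\cdot\|$ for the Euclidean norm and $|\cdot|$ for the maximum norm.

\section{The geometry of numbers and planar lattices}\label{s:lattices}

Let $s_1(\Lambda)\leq\dots\leq s_r(\Lambda)$ denote the successive minima of a Euclidean lattice $\Lambda$ of rank $r$, and let $\Lambda^*$ be its dual. We shall use the classical estimates
\begin{equation}\label{eq:mink}
\det(\Lambda)\leq\prod_{i=1}^r s_i(\Lambda)\ll_r\det(\Lambda)
\quad\text{and}\quad s_r(\Lambda)s_1(\Lambda^*)\asymp_r 1,
\end{equation}
for which see \cite[Chapter VIII]{cassels}. If $r=2$ and $\bv\in\Lambda$ is primitive, then
\begin{equation}\label{eq:primitive}
s_2(\Lambda)\leq\|\bv\|+\det(\Lambda)/\|\bv\|.
\end{equation}
Indeed, a vector completing $\bv$ to a basis lies at distance $\det(\Lambda)/\|\bv\|$ from $\RR\bv$, and we may reduce it modulo $\ZZ\bv$.

Let $I,J$ be integers with $1\leq I\leq J/D$ and let $K$ be a large real number. Put
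\begin{equation}\label{eq:parameters}
R=K^J,\qquad Y=K^{DI},\qquad j_0=J-I+1.
\end{equation}
Fix a set $\mathcal P$ of $dJ$ primes in $(K,2K]$, as we may when $K$ is large. For $\beta\in\RR$ and $m\in\NN$ define
$$
\Gamma_m(\beta)=\left\{\left(\frac qY,~\Big(\frac Rm\Big)^D(q\beta m^D-b)\right):(q,b)\in\ZZ^2\right\}.
$$
This lattice has determinant $(R/m)^D/Y$, and it depends on $\beta$ only through the class of $\beta m^D$ modulo $1$. The next result produces a chain of moduli along which it has two short independent vectors.

\begin{lemma}\label{lem:chain}
Suppose that $s_1(\Gamma_1(\beta))\geq c_0>0$ and that $K$ is large in terms of $d$ and $J$. Then there are distinct primes $p_1,\dots,p_J\in\mathcal P$ such that the products $m_j=p_1\cdots p_j$ satisfy
\begin{equation}\label{eq:chain}
s_2(\Gamma_{m_j}(\beta))\ll K^{-D(j-j_0)/2}\qquad(j_0\leq j\leq J).
\end{equation}
The implied constant depends only on $c_0$, $d$ and $J$.
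\end{lemma}

\begin{proof}
Write $\Gamma_m=\Gamma_m(\beta)$ and $m_0=1$. For any choice of the primes we have $\det(\Gamma_{m_j})\asymp K^{D(j_0-1-j)}$. We choose them inductively so that
\begin{equation}\label{eq:induct}
s_2(\Gamma_{m_j})\ll K^{D(j_0-1-j)}+K^{D(j_0-j)/2}\qquad(0\leq j\leq J).
\end{equation}
This suffices, since the second term dominates when $j\geq j_0$. The case $j=0$ follows from \eqref{eq:mink} and the hypothesis on $s_1(\Gamma_1)$.

Suppose that $m=m_j$ has been chosen, with $j<J$. Then $m\leq(2K)^{J-1}\leq R$. Let $\bv$ be a shortest non-zero vector of $\Gamma_m$, corresponding to the coprime pair $(q,b)$. We have
$$
\|\bv\|\ll\det(\Gamma_m)^{1/2}=(R/m)^{D/2}Y^{-1/2}.
$$
If $q=0$ then $\|\bv\|\geq(R/m)^D$, which is impossible for large $K$. Moreover $|q|\leq Y\|\bv\|\ll R^{d/2}$, since $Y\leq R$. Hence $0<|q|<K^{DJ}$, and $q$ has fewer than $DJ$ prime factors in $\mathcal P$. We may therefore choose $p=p_{j+1}\in\mathcal P$ not dividing $qm$.

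The vector $\bv$ also lies in $\Gamma_{mp}$, where it corresponds to the pair $(q,bp^D)$. This pair is coprime, so that $\bv$ is primitive in $\Gamma_{mp}$. By \eqref{eq:mink} and \eqref{eq:primitive},
$$
s_2(\Gamma_{mp})\leq\|\bv\|+\frac{\det(\Gamma_m)}{p^D\|\bv\|}
\ll K^{D(j_0-1-j)/2}+K^{-D}s_2(\Gamma_m).
$$
Inserting \eqref{eq:induct} for $j$, we obtain \eqref{eq:induct} for $j+1$.
\end{proof}

\section{Free rational points and the dual lattice}\label{s:free}

Let $x\in V(\QQ)$ be represented by the primitive vector $\x\in\ZZ^n$. Once an adelic metric on $V$ has been fixed, the tangent space at $x$ carries a Euclidean lattice of rank $n-2$. Let $\mu(x)$ be its least slope, and let $h(x)=(n-d)\log H(x)+O(1)$ be the logarithmic anticanonical height. Apart from the finitely many points with $h(x)\leq 0$, Peyre's definition \cite[D\'ef.~4.11]{peyre-free} reads
$$
\ell(x)=\frac{\max\{(n-2)\mu(x),0\}}{h(x)}.
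$$
A change of metric alters $\mu(x)$ and $h(x)$ by $O(1)$. From now on, implied constants may depend on $f$, on the metric and on $\ve$.

Put $\Lambda_x=\{\y\in\ZZ^n:\y.\nabla f(\x)=0\}$, which contains $\x$ by Euler's identity. For the metric induced from $\PP^{n-1}$, the tangent lattice is $\Lambda_x/\ZZ\x$, with the quotient norm divided by $\|\x\|$. Furthermore, the slopes of a lattice agree with the negative logarithms of its successive minima up to $O(1)$. Both facts are explained in \cite[\S3]{BS}, and together they give
\begin{equation}\label{eq:mu}
\mu(x)=\log H(x)-\log s_{n-2}(\Lambda_x/\ZZ\x)+O(1).
\end{equation}
We shall work with the dual quantity
$$
\varrho(x)=\min\left\{\dist(\z,\RR\nabla f(\x)):\z\in\ZZ^n\setminus\RR\nabla f(\x),~\z.\x=0\right\}.
$$

\begin{lemma}\label{lem:dual}
Let $0<\ve<1$ and let $\tau$ be given by \eqref{eq:tau}. There are constants $C_1,C_2>0$ such that, for all but finitely many $x\in V(\QQ)$,
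$$
\varrho(x)\leq C_1H(x)^{-\tau}\quad\Longrightarrow\quad\ell(x)<\ve
\quad\Longrightarrow\quad\varrho(x)\leq C_2H(x)^{-\tau}.
$$
\end{lemma}

\begin{proof}
Since $\Lambda_x$ is a primitive sublattice of $\ZZ^n$, every homomorphism $\Lambda_x\to\ZZ$ has the form $\y\mapsto\z.\y$ with $\z\in\ZZ^n$. Its norm is $\dist(\z,\RR\nabla f(\x))$. It factors through $\Lambda_x/\ZZ\x$, with the same norm, exactly when $\z.\x=0$. Hence $\varrho(x)=s_1((\Lambda_x/\ZZ\x)^*)$. It follows from \eqref{eq:mink} and \eqref{eq:mu} that
$$
\mu(x)-\frac{\ve h(x)}{n-2}=\log\varrho(x)+\tau\log H(x)+O(1).
$$
When $h(x)>0$, the left hand side is negative if and only if $\ell(x)<\ve$.
\end{proof}

We can now justify the remarks that follow Theorem~\ref{t:bound}.

\begin{example}
Let $W\subset\PP^{n-3}$ be a smooth hypersurface of degree $d$, defined by $f_0(x_3,\dots,x_n)=0$, and take $f=x_1^d-x_2^d+f_0$. Put $P=c_1B^{1-\tau/D}$ for a small constant $c_1>0$. Consider the vectors $\x=(s,s,\x')$, where $s$ is an integer in $(B/2,B]$ and $\x'$ is a primitive zero of $f_0$ with $|\x'|\leq P$. They represent distinct points of $V(\QQ)$, of height $s$.

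The vector $\z=(1,-1,0,\dots,0)$ is orthogonal to $\x$. It is not proportional to $\nabla f(\x)$, because $\nabla f_0(\x')\neq\mathbf 0$. Thus
$$
\varrho(x)\leq\left\|\z-\frac{\nabla f(\x)}{ds^D}\right\|\ll(P/B)^D=c_1^DB^{-\tau}.
$$
If $c_1$ is small enough and $B$ is large, Lemma~\ref{lem:dual} yields
\begin{equation}\label{eq:lower}
E_{V,\ve}(B)\gg B\,N_W(P).
\end{equation}

Suppose that $n\geq 6$ is even. Take $f_0=F(\y)-F(\y')$, where $F$ is the sum of the $d$th powers of $(n-2)/2$ variables. There are $\gg P^{(n-2)/2}$ primitive vectors with $|\y|\leq P$, and $F$ takes $O(P^d)$ values on them. Cauchy's inequality gives $N_W(P)\gg P^{n-2-d}$, whence
$$
E_{V,\ve}(B)\gg B^{1+(n-2-d)(1-\tau/D)}\geq B^{n-1-\theta-d}.
$$

For arbitrary $W$, suppose instead that $E_{V,\ve}(B)\ll B^{n-d}$. Then \eqref{eq:lower} gives $N_W(P)\ll P^\kappa$, with
$$
\kappa=\frac{n-d-1}{1-\tau/D}\leq n-d-1+\frac{(n-2)\tau}{d-2}\leq n-d+\frac{(1-\ve)n}{d-2}.
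$$
Since $d^2/(d-2)\leq d+6$, this implies \eqref{eq:barrier} when $(1-\ve)n\leq\lambda d^2$ and $\lambda<1$.
\end{example}

\section{The determinant method}\label{s:det}

Let $G_1,\dots,G_n\in\ZZ[h_1,\dots,h_n]$ be forms of degree $D$ whose only common zero in $\CC^n$ is the origin, and let $r\geq 0$ be an integer. We consider polynomials in the variables
$$
h_1,\dots,h_n,\qquad a_1,\dots,a_r,\qquad u_1,\dots,u_{2n}.
$$
We give $h_i$ the weight $1$, $a_l$ the weight $l-\frac12$, and $u_i$ the weight $D$. The weight of a polynomial is the largest weight of a monomial occurring in it. Put
$$
\sigma_r=\sum_{l=1}^r\frac{1}{l-\frac12}.
$$
The following result takes the place of Weyl differencing. It is essential that the coefficients of the polynomials $P_i$ are unrestricted.

\begin{lemma}\label{lem:det}
Let $A,\lambda>0$ and $C\geq 1$, and put $k=\lfloor r+\sigma_rA/\lambda\rfloor$. There are constants $K_0$ and $C_0$, depending only on $G_1,\dots,G_n$ and $r,A,\lambda,C$, with the following property. Let $K\geq K_0$ and let $S\subset\ZZ^n$ be a finite set, with coordinate functions $h_1,\dots,h_n$. Let $a_1,\dots,a_r$ and $u_1,\dots,u_{2n}$ be integer-valued functions on $S$ such that:
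\begin{enumerate}
\item[(i)] as a function on $S$, each $G_i(\h)$ lies in the real span of $u_1,\dots,u_{2n}$;
\item[(ii)] $|h_i|\leq CK^A$ and $|a_l|\leq CK^A$ on $S$, for all $i$ and $l$;
\item[(iii)] for each $i\leq 2n$ there is a polynomial $P_i\in\RR[\h,\ba]$ of weight less than $D$ such that $|u_i-P_i(\h,\ba)|\leq CK^{-\lambda D}$ on $S$.
\end{enumerate}
Then, for every prime $p$, the image of $S$ in $\FF_p^n$ has at most $C_0p^k$ elements.
\end{lemma}

\begin{proof}
Let $L=3n+r$, and identify monomials with their exponent vectors $\e\in\ZZ_{\geq0}^L$. Let $\bw$ be the vector of weights. Let $\bc\in\RR^L$ have entry $A$ at each $h_i$ and $a_l$, and entry $-\lambda D$ at each $u_i$.

Order the monomials first by weight, then by total degree in $\h$, and finally lexicographically. This order is compatible with multiplication. Call a monomial \emph{standard} if, as a function on $S$, it is not a real linear combination of smaller monomials. The set $\cM$ of standard monomials is closed under taking divisors. Its subset $\cM_t=\{\e\in\cM:\bw.\e\leq t\}$ is a basis for the space of functions on $S$ given by polynomials of weight at most $t$.

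By the Nullstellensatz there is an integer $e_0\geq D$, depending only on the $G_i$, such that every monomial of degree $e_0$ in $\h$ can be written as $\sum_iF_i(\h)G_i(\h)$, with rational forms $F_i$ of degree $e_0-D$. By (i), such a monomial agrees on $S$ with a combination of monomials of the same weight and of smaller degree in $\h$. Hence
\begin{equation}\label{eq:h-degree}
\text{every element of $\cM$ has degree less than $e_0$ in $\h$.}
\end{equation}

Fix $t$ and let $s=\#\cM_t$. We can find $s$ points of $S$ at which the matrix of values of the monomials in $\cM_t$ is non-singular. Its determinant is a non-zero integer. Now replace $u_i$ by $u_i-P_i(\h,\ba)$ in each of these monomials. This changes each monomial by a polynomial of strictly smaller weight, and hence, on $S$, by a combination of standard monomials of smaller weight. The determinant is therefore unchanged. Estimating it by means of (ii) and (iii), we obtain
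$$
1\leq s!\prod_{\e\in\cM_t}C^{2t}K^{\bc.\e}.
$$
Since $s$ is bounded in terms of $t$ and $L$, it follows that
\begin{equation}\label{eq:det}
\sum_{\e\in\cM_t}\bc.\e\geq-\frac{C(t)}{\log K},
\end{equation}
where $C(t)$ depends only on $t$, $L$ and $C$.

We claim that there are constants $K_0$ and $t_0\in\NN$ such that, whenever $K\geq K_0$,
\begin{equation}\label{eq:claim}
\#\cM_t<\binom{t+k+1}{k+1}\quad\text{for some integer $0\leq t\leq t_0$.}
\end{equation}
If not, then for each integer $N\geq2$ there is a configuration satisfying (i)--(iii), with $K\geq N$, in which $\#\cM_t\geq\binom{t+k+1}{k+1}$ for all integers $0\leq t\leq N$. For each $t$ there are only finitely many possibilities for $\cM_t$. By a diagonal argument we may pass to a subsequence along which every $\cM_t$ is eventually constant. The limiting set $\cM^\infty\subset\ZZ_{\geq0}^L$ is closed under taking divisors and satisfies \eqref{eq:h-degree}. In view of \eqref{eq:det}, it also satisfies
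\begin{equation}\label{eq:limit}
\#\cM_t^\infty\geq\binom{t+k+1}{k+1}\quad\text{and}\quad\sum_{\e\in\cM_t^\infty}\bc.\e\geq0
\end{equation}
for every integer $t\geq0$.

By Dickson's lemma, the complement of $\cM^\infty$ has finitely many minimal elements under divisibility. If the integer $T$ exceeds all their coordinates, then whether $\e$ lies in $\cM^\infty$ depends only on the numbers $\min\{e_\nu,T\}$. Thus $\cM^\infty$ is a finite disjoint union of sets $\e'+\ZZ_{\geq0}^\Omega$, where $\Omega\subset\{1,\dots,L\}$ is the set of coordinates that are allowed to vary. By \eqref{eq:h-degree}, no $\Omega$ contains the index of a variable $h_i$. Let $\kappa$ be the largest value of $\#\Omega$. The first part of \eqref{eq:limit} shows that $\kappa\geq k+1$.

Comparing with an integral over a simplex, we find that
$$
\sum_{\substack{\e\in\e'+\ZZ_{\geq0}^\Omega\\ \bw.\e\leq t}}\bc.\e
=\frac{t^{\#\Omega+1}}{(\#\Omega+1)!\prod_{\nu\in\Omega}w_\nu}\sum_{\nu\in\Omega}\frac{c_\nu}{w_\nu}+O(t^{\#\Omega})
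$$
as $t\to\infty$. If $\#\Omega=\kappa$, then $\Omega$ contains the indices of at least $\kappa-r$ of the variables $u_i$. Hence
$$
\sum_{\nu\in\Omega}\frac{c_\nu}{w_\nu}\leq\sigma_rA-\lambda(\kappa-r)<0,
$$
by the definition of $k$. For large $t$ this contradicts the second part of \eqref{eq:limit}, and so \eqref{eq:claim} is proved.

Finally, let $\overline S$ be the image of $S$ in $\FF_p^n$. We argue as for the footprint bound of coding theory. Define standard monomials in $\h$ as before, but now for $\FF_p$-valued functions on $\overline S$. They form a basis for the space of all such functions, so that there are $\#\overline S$ of them. They are closed under taking divisors, and all their exponents are less than $p$.

Suppose that one of them has $k+1$ exponents that are at least $t_0$. Then, for any $t\leq t_0$, the $\binom{t+k+1}{k+1}$ monomials of degree at most $t$ in the corresponding variables are linearly independent on $\overline S$. They are then linearly independent over $\RR$ on $S$, contrary to \eqref{eq:claim}. Hence each standard monomial has at most $k$ exponents that are at least $t_0$, and it follows that $\#\overline S\leq(2t_0)^np^k$.
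\end{proof}

\section{Treatment of the non-free points}

We proceed to the proof of Theorem~\ref{t:bound}. Write $\G=\nabla f$ and note that $0<\tau<1$. Let $\cX(R)$ be the set of primitive vectors $\x\in\ZZ^n$ with
$$
f(\x)=0,\qquad R/2<|\x|\leq R,\qquad\ell(x)<\ve.
$$
Since $n-1-\theta>0$, a dyadic decomposition reduces our task to proving that
\begin{equation}\label{eq:goal}
\#\cX(R)\ll_\eta R^{n-1-\theta+\Delta(\theta)+\eta}
\end{equation}
for all large $R$.

Fix an integer $J\geq 3n/\eta$ for which $I=\lfloor J\tau/D\rfloor\geq3$, and allow implied constants to depend on $J$. Put $K=R^{1/J}$ and adopt the notation \eqref{eq:parameters}. Then $Y\leq R^\tau$ and $j_0+1\leq J-1$.

By Lemma~\ref{lem:dual}, we can attach to each $\x\in\cX(R)$ a vector $\z\in\ZZ^n\setminus\RR\G(\x)$ and a real number $\beta$ such that
\begin{equation}\label{eq:close}
|\z-\beta\G(\x)|\ll1/Y.
\end{equation}
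After subtracting $\lfloor\beta\rfloor\G(\x)$ from $\z$, we may assume that $0\leq\beta<1$. For any non-zero $(q,b)\in\ZZ^2$, the integer vector $q\z-b\G(\x)$ is non-zero. Thus
$$
1\leq|q\z-b\G(\x)|\ll|q|/Y+R^D|q\beta-b|,
$$
which means that $s_1(\Gamma_1(\beta))\gg1$. Lemma~\ref{lem:chain} now attaches primes $p_1,\dots,p_J\in\mathcal P$ to $\x$. There are $O(1)$ possible sequences, and so it is enough to count the $\x$ that give rise to a fixed one. Note that $m_{J-1}\leq R<m_J$.

Next we make $\beta$ discrete. Put
$$
M=m_{j_0+1}\quad\text{and}\quad Q=\lceil(R/M)^DY\rceil,
$$
and round $\beta$ down to a multiple of $1/(M^DQ)$. This changes $\beta$ by at most $1/(R^DY)$, so that \eqref{eq:close} remains true. Each lattice $\Gamma_m(\beta)$ is moved by a shear of norm at most $2$, so that \eqref{eq:chain} remains true as well. We may now partition our vectors $\x$ in either of two ways.
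\begin{enumerate}
\item[(A)] According to the value of $\beta$. The number of parts is at most $M^DQ\ll R^DY\leq R^d$.
\item[(B)] According to the value of $\beta M^D$ modulo $1$. Since $(R/M)^D\leq Y$, the number of parts is at most $Q\ll R^2$.
\end{enumerate}

\begin{lemma}\label{lem:branch}
Let $\cX$ be a part of one of these partitions, and let $\nu_j$ be the number of residue classes modulo $m_j$ that meet $\cX$. For $j_0<j<J$ we have $\nu_{j+1}\ll\nu_jK^{k_j}$, where $k_j=0$ in case \textup{(A)} and
$$
k_j=\min\left\{n-1,~D+\frac{2\sigma_DJ}{j-j_0}\right\}
$$
in case \textup{(B)}.
\end{lemma}

\begin{proof}
Put $m=m_j$ and $p=p_{j+1}$, so that $p\nmid m$. Fix $\x_0\in\ZZ^n\cap[0,m)^n$ and let
$$
S=\{\h\in\ZZ^n:\x_0+m\h\in\cX\}.
$$
We must show that $S$ meets $O(K^{k_j})$ classes modulo $p$. The congruence $f(\x_0+m\h)\equiv0\bmod p$ gives the bound $O(K^{n-1})$. The remaining bounds will come from Lemma~\ref{lem:det}.

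We regard $\x=\x_0+m\h$, $\z$ and $\beta$ as functions on $S$, and we note that $|\h|\leq2R/m$ on $S$. Write
$$
\beta m^D=\gamma+\sum_{l=1}^Da_lm^{l-1},
$$
with $0\leq\gamma<1$ and integers $0\leq a_l<m$. Since $M\mid m$, the number $\gamma$ is constant on $S$ in both cases. In case (A) the digits $a_l$ are constant too. We may also write
$$
\G(\x_0+m\h)=\sum_{i=0}^Dm^{D-i}\G^{(i)}(\h),
$$
where $\G^{(i)}$ is a vector of integral forms of degree $D-i$, depending on $\x_0$, and $\G^{(0)}=\G$. Combining these two expansions, we get
$$
\beta\G(\x)=\gamma\G(\h)+\mathbf P(\h,\ba)+\mathbf Z,
$$
where
\begin{align*}
\mathbf P(\h,\ba)&=\sum_{i=1}^D\Big(\gamma+\sum_{l=1}^ia_lm^{l-1}\Big)m^{-i}\G^{(i)}(\h),\\
\mathbf Z&=\sum_{0\leq i<l\leq D}a_lm^{l-1-i}\G^{(i)}(\h).
\end{align*}
The vector $\mathbf Z$ is integral. The components of $\mathbf P$ have weight less than $D$, because $(l-\frac12)+(D-i)<D$ for $l\leq i$. By \eqref{eq:close}, the integer vector $\z'=\z-\mathbf Z$ satisfies
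$$
\z'=\gamma\G(\h)+\mathbf P(\h,\ba)+O(1/Y).
$$

Put $\lambda=(j-j_0)/2$. The lattice $\Gamma_m(\beta)$ is determined by $\gamma$. Hence \eqref{eq:chain} supplies linearly independent pairs $(q_1,b_1),(q_2,b_2)\in\ZZ^2$, not depending on $\h$, with
$$
|q_i|/Y+(R/m)^D|q_i\gamma-b_i|\ll K^{-\lambda D}\qquad(i=1,2).
$$
Let $u_1,\dots,u_{2n}$ be the components of the two integer vectors $\bu^{(i)}=q_i\z'-b_i\G(\h)$. Then
$$
|\bu^{(i)}-q_i\mathbf P(\h,\ba)|\ll|q_i\gamma-b_i|\,|\G(\h)|+|q_i|/Y\ll K^{-\lambda D},
$$
which is hypothesis (iii) of Lemma~\ref{lem:det}. Hypothesis (i) follows from the identity
$$
q_2\bu^{(1)}-q_1\bu^{(2)}=(q_1b_2-q_2b_1)\G(\h),
$$
and (ii) holds with $A=J$. The components of $\G$ have no common zero other than the origin, since $f$ is non-singular.

In case (A) we apply Lemma~\ref{lem:det} with $r=0$, absorbing the constants $a_l$ into the coefficients of $\mathbf P$. This gives $k=0$. In case (B) we apply it with $r=D$, which gives $k\leq D+2\sigma_DJ/(j-j_0)$. The constants $K_0$ and $C_0$ are independent of $\x_0$, $m$ and $\cX$. Since $p\leq2K$, the lemma follows.
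\end{proof}

A residue class modulo $m_J$ contains $O(1)$ vectors with $|\x|\leq R$, so that $\#\cX\ll\nu_J$. At the other end of the chain, $M$ is a product of $j_0+1$ distinct large primes, and so $f$ has $O(M^{n-1})$ zeros modulo $M$. Since $j_0+1\leq J(1-\tau/D)+3$, we deduce that
$$
\nu_{j_0+1}\ll K^{(n-1)(j_0+1)}\leq R^{n-1-\theta+\eta}.
$$
Lemma~\ref{lem:branch} now gives
\begin{equation}\label{eq:part}
\#\cX\ll R^{n-1-\theta+\eta}K^\Sigma,\quad\text{where}\quad\Sigma=\sum_{j_0<j<J}k_j.
\end{equation}

In case (A) we have $\Sigma=0$ and there are $O(R^d)$ parts. Thus
\begin{equation}\label{eq:A}
\#\cX(R)\ll R^{n-1-\theta+d+\eta}.
\end{equation}
In case (B) the difference $j-j_0$ runs from $1$ to $I-2$, and therefore
$$
\Sigma\leq DI+\int_0^{J\tau/D}\min\left\{n-1,\frac{2\sigma_DJ}{t}\right\}\mathrm dt
\leq J+J\int_0^\theta\min\left\{1,\frac{2\sigma_D}{y}\right\}\mathrm dy.
$$
The last integrand is at most $(2\sigma_D+1)/(1+y)$. Moreover $\sigma_D\leq2+\log D$, by the convexity of $1/t$. Hence
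$$
\Sigma/J\leq1+(5+2\log d)\log(1+\theta).
$$
Summing \eqref{eq:part} over the $O(R^2)$ parts, we obtain
\begin{equation}\label{eq:B}
\#\cX(R)\ll R^{n-1-\theta+3+(5+2\log d)\log(1+\theta)+\eta}.
\end{equation}
Together, \eqref{eq:A} and \eqref{eq:B} give \eqref{eq:goal}, and Theorem~\ref{t:bound} is proved.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Since $E_{V,0}(B)=0$, we may assume that $\ve>0$. We have $\tau\geq1-\ve\geq n_d/n$, whence
$$
\theta\geq\frac{(n-1)n_d}{(d-1)n}>\frac{n_d-1}{d-1}=d-1+\Delta(2d-1).
$$
If $\theta\leq2d-1$, this gives $\theta-\Delta(\theta)>d-1$, because $\Delta$ is non-decreasing. If $\theta>2d-1$, the same inequality follows from $\Delta(\theta)\leq d$. In both cases $n-1-\theta+\Delta(\theta)<n-d$, and it remains to apply Theorem~\ref{t:bound} with a small enough $\eta$.
\end{proof}

\section{The asymptotic formula}

In view of \eqref{eq:nd}, Theorem~\ref{t:asymp} follows from Theorem~\ref{t:main} and the next result. This is the theorem of Diao and Wurzinger with the weight removed.

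\begin{lemma}\label{lem:DW}
The formula \eqref{eq:manin} holds for $n\geq2^{d+1}-3$.
\end{lemma}

\begin{proof}
By \cite[Eq.~(1.1)]{DW} there exists $\eta_0>0$, depending only on $d$ and $n$, such that
\begin{equation}\label{eq:DW}
\sum_{\substack{\x\in\ZZ^n\\ f(\x)=0}}\omega(\x/B)=\mathfrak S\,\mathfrak J_\omega B^{n-d}+O_{f,\omega}(B^{n-d-\eta_0})
\end{equation}
for $B\geq1$ and every smooth $\omega:\RR^n\to[0,1]$ with compact support in $(-1,1)^n\setminus\{\mathbf0\}$. Here $\mathfrak S$ is the singular series and $\mathfrak J_\omega$ is the singular integral, both absolutely convergent. By Fourier inversion, $\mathfrak J_\omega$ is the integral of $\omega$ against the Leray measure on $f=0$. By homogeneity, this measure gives the set $0<|\x|\leq t$ the mass $\sigma_\infty t^{n-d}$, for a constant $\sigma_\infty$.

Let $\mathcal D$ be the Fr\'echet space of smooth real functions supported on $\frac18\leq|\x|\leq\frac34$. Every element of $\mathcal D$ is a linear combination of two weights of the above kind, and so it satisfies \eqref{eq:DW}. After division by $B^{n-d-\eta_0}$, the error terms form a pointwise bounded family of continuous linear functionals on $\mathcal D$, indexed by $B$. By the Banach--Steinhaus theorem there is an integer $k$ such that the error term is $O_f(\|\omega\|_{C^k}B^{n-d-\eta_0})$, uniformly for $\omega\in\mathcal D$.

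For small $\xi>0$, we bound the indicator function of $\frac14<|\x|\leq\frac12$ above and below by functions $\omega_\pm\in\mathcal D$. We can arrange that they agree with it outside the $\xi$-neighbourhood of the boundary, and that $\|\omega_\pm\|_{C^k}\ll\xi^{-k}$. The number of integer zeros of $f$ with $B/4<|\x|\leq B/2$ is therefore
$$
\mathfrak S\sigma_\infty\left((B/2)^{n-d}-(B/4)^{n-d}\right)+O\left(B^{n-d}(\xi+\xi^{-k}B^{-\eta_0})\right).
$$
We take $\xi=B^{-\eta_0/(k+1)}$, sum over dyadic ranges and apply M\"obius inversion. This gives \eqref{eq:manin} with $c=\mathfrak S\sigma_\infty/(2\zeta(n-d))$. The latter is the usual product of local densities, which agrees with Peyre's constant by \cite[\S5]{peyre-duke}.
\end{proof}

\end{document}
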